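\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=black]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{remark*}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}

\title{Stochastic homogenization of fully nonlinear L\'evy-type operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\parskip 0.1 truein
\parindent0ex

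\begin{abstract}
We consider fully nonlinear, possibly nonconvex, L\'evy-type operators of order
$\alpha\in(0,2)$ with rapidly oscillating random coefficients. The kernels are
comparable to that of the fractional Laplacian and need not be symmetric if
$\alpha<1$. For media with a finite range of dependence we prove homogenization
with an algebraic rate. Homogenization persists if the mixing rate is a large
negative power of the logarithm, and it can fail for small powers. In
particular, ergodicity does not suffice, in contrast with equations of second
order.
\end{abstract}

\section{Introduction}

This article concerns the limit $\eps\to0$ in the equation
$u^\eps-F^\eps u^\eps=g$ in $\R^d$, where $F^\eps$ is a nonlinear nonlocal
operator with random coefficients. The model is the Isaacs operator
\begin{align}\label{eq:isaacs}
F^\eps u(x)=\inf_i\sup_j\bigg\{\int_{\R^d}\frac{u(y)-u(x)}{|x-y|^{d+\alpha}}\,
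\Lambda^{ij}\Big(\frac x\eps,\frac y\eps\Big)\,dy
+f^{ij}\Big(\frac x\eps\Big)\bigg\}
\end{align}
with $\alpha\in(0,2)$ and $\gamma^{-1}\le\Lambda^{ij}\le\gamma$. For $\alpha<1$
we impose no symmetry. For $\alpha\ge1$ we assume
$\Lambda^{ij}(x,x+z)=\Lambda^{ij}(x,x-z)$ and take the principal value.

Kassmann, Piatnitski and Zhizhina \cite{KPZ19} homogenized linear operators of
this form with symmetric random kernels and with non-symmetric periodic kernels.
The known approach to nonlinear, non-variational problems in random media rests
on an Aleksandrov--Bakelman--Pucci (ABP) estimate, and this estimate is false
for the class \eqref{eq:isaacs}. We show that homogenization nevertheless takes
place under a very weak mixing condition, and that such a condition cannot be
dropped.

It is convenient to work with a slightly larger class. Put
$d\mu=|z|^{-d-\alpha}dz$ and
\[
\Delta_zu(x)=
\begin{cases}
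u(x+z)-u(x)&\text{if }\alpha<1,\\
\frac12\big(u(x+z)+u(x-z)\big)-u(x)&\text{if }\alpha\ge1.
\end{cases}
\]
A \emph{jet} is a pair $P=(\xi,\vartheta)\in\R^d\times L^1(\mu)$, where $\xi=0$
unless $\alpha=1$, and $\vartheta$ is even if $\alpha\ge1$. Jets form a
separable Banach space $\J$ with norm $\|P\|=|\xi|+\int|\vartheta|\,d\mu$. The
jet $Du(x)$ of a function has $\vartheta(z)=\Delta_zu(x)$ and, if $\alpha=1$,
$\xi=\nabla u(x)$. The extremal operators are
\[
\M^+(P)=\gamma|\xi|+\int(\gamma\vartheta_+-\gamma^{-1}\vartheta_-)\,d\mu,\qquad
\M^-(P)=-\M^+(-P),
\]
and we write $\M^\pm u=\M^\pm(Du)$. Fix $\gamma,K\ge1$. An \emph{operator} is a
function $F:\J\times\R^d\to\R$ such that
\begin{gather}
\M^-(P-Q)\le F(P,x)-F(Q,x)\le\M^+(P-Q),\label{eq:ell}\\
|F(0,x)|\le K,\qquad |F(P,x)-F(P,y)|\le K(1+\|P\|)|x-y|.\label{eq:lip}
\end{gather}
The dilation $S_\eps(\xi,\vartheta)=(\xi,\eps^{-\alpha}\vartheta(\eps\,\cdot))$
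is an isometry of $\J$ that preserves $\M^\pm$. We study the bounded viscosity
solution of
\begin{align}\label{eq:eps}
u^\eps-F\big(S_\eps Du^\eps(x),\tfrac x\eps\big)=g\qquad\text{in }\R^d,
\end{align}
where $g$ is bounded and Lipschitz. This covers \eqref{eq:isaacs} if the
functions $f^{ij}(x)$ and $\Lambda^{ij}(x,x+z)$ are uniformly bounded and
uniformly Lipschitz in $x$. They need only be measurable in $z$.

With pointwise convergence, the set $\Omega$ of all operators is a compact
metrizable space. A \emph{random medium} is a Borel probability measure $\PP$ on
$\Omega$ that is invariant under integer translations of $x$. Let $\F(U)$ be the
$\sigma$-algebra generated by $F(P,x)$ with $P\in\J$ and $x\in U$. The medium
has \emph{mixing rate} $\varrho$, a non-increasing function, if
\begin{align}\label{eq:mix}
|\PP(E_1\cap E_2)-\PP(E_1)\PP(E_2)|\le A^d\varrho(r)
\end{align}
whenever $A,r\ge1$, $E_i\in\F(U_i)$, and the sets $U_1,U_2$ lie in a common ball
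of radius $Ar$ at distance at least $r$ from each other. Our problem is the
following.

\hspace*{3ex}\begin{minipage}{0.85\textwidth}
Decide whether there is a deterministic operator $\bar F$, independent of $x$,
such that $u^\eps$ is almost surely close to the solution of
\begin{align}\label{eq:eff}
\bar u^\eps-\bar F\big(S_\eps D\bar u^\eps\big)=g\qquad\text{in }\R^d,
\end{align}
and estimate the error.
\end{minipage}

We give the answer in three settings.

\emph{(I) Finite range of dependence:} Here $\varrho=0$. This holds if
$\F(U_1)$ and $\F(U_2)$ are independent whenever
$\operatorname{dist}(U_1,U_2)\ge1$.

\begin{theorem}\label{theo:rate}
Let $d\ge1$, $\alpha\in(0,2)$ and $\varrho=0$. There are
$\beta=\beta(d,\alpha,\gamma)>0$, $C=C(d,\alpha,\gamma,K)$, a deterministic
operator $\bar F$ independent of $x$, and a random variable $\eps_0\in(0,1]$
with
\[
\PP(\eps_0<1/t)\le C\exp(-t^\beta)\qquad(t\ge1),
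\]
such that for all $\eps\le\eps_0$ and all $g$ with
$\|g\|_\infty,\|\nabla g\|_\infty\le K$
\[
|u^\eps(x)-\bar u^\eps(x)|\le C\eps^\beta(1+|x|)^{\alpha/2}\qquad(x\in\R^d).
\]
\end{theorem}

\begin{remark*}
\begin{enumerate}
\item[(i)] If the kernels $\Lambda^{ij}(x,x+z)$ depend on $z$ only through
$z/|z|$, as in \cite{Sch13}, then $\bar F\circ S_\eps=\bar F$. So $\bar u^\eps$
does not depend on $\eps$, and it is the limit of $u^\eps$. For general kernels
the dilation in \eqref{eq:eff} is needed even when $F$ is deterministic and
independent of $x$, in which case $\bar F=F$.
\item[(ii)] If $F$ is linear, so is $\bar F$. For $\alpha<1$ we thus obtain a
random and quantitative counterpart of the non-symmetric theorem of
\cite{KPZ19}, in every dimension. Our hypothesis concerns the whole kernel
$\Lambda(x,\cdot)$ as a random field in $x$. Kernels that depend on the medium
near both endpoints of a jump are in general not covered.
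\item[(iii)] For $\alpha=1$ the theorem applies to
$u+(-\Delta)^{1/2}u+H(\nabla u,x/\eps)=g$ with a Lipschitz, nonconvex random
Hamiltonian $H$. Again $\bar u^\eps$ does not depend on $\eps$.
\end{enumerate}
\end{remark*}

\emph{(II) Logarithmic mixing:}

\begin{theorem}\label{theo:mix}
Let $d\ge1$ and $\alpha\in(0,2)$. There is $p_*=p_*(d,\alpha,\gamma)$ with the
following property. If $\varrho(r)=O((\log r)^{-p_*})$ as $r\to\infty$, then
there is a deterministic operator $\bar F$, independent of $x$, such that almost
surely $u^\eps-\bar u^\eps\to0$ locally uniformly for every bounded Lipschitz
function $g$.
\end{theorem}

\emph{(III) Media without homogenization:} Let $d\ge2$ and $\lambda\in(0,1)$.
Write $\Delta^e_zu(x)=\frac12(u(x+z)+u(x-z))-u(x)$ and set
\begin{align}\label{eq:I}
Iu(x)=\int_{\R^d}\Big(\Delta^e_zu(x)
+\lambda\,\frac{z_1^2-z_2^2}{|z|^2}\,\big|\Delta^e_zu(x)\big|\Big)\,d\mu(z).
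\end{align}
This operator is invariant under translations and under $S_\eps$. It satisfies
\eqref{eq:ell} with $\gamma=(1-\lambda)^{-1}$, which may be arbitrarily close to
$1$.

\begin{theorem}\label{theo:counter}
Let $d\ge2$, $\alpha\in(0,2)$ and $\lambda\in(0,1)$. There is a stationary
ergodic random field $f$, with $|f|\le1$ and a deterministic Lipschitz constant,
such that the solution of $u^\eps-Iu^\eps=f(x/\eps)$ satisfies almost surely
\[
\limsup_{\eps\to0}u^\eps(x)\ge\tfrac12,\qquad
\liminf_{\eps\to0}u^\eps(x)\le-\tfrac12\qquad(x\in\R^d).
\]
One can arrange in addition either of the following properties.
\begin{enumerate}
\item[(a)] The two bounds hold along deterministic sequences of $\eps$, so that
$u^\eps$ does not converge in probability either.
\item[(b)] The mixing rate satisfies $\varrho(r)=O((\log r)^{-p})$ for every
$p<1$.
\end{enumerate}
\end{theorem}

For $F=I+f$ and $g=0$, any solution of \eqref{eq:eff} would be a constant
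independent of $\eps$. Hence Theorems \ref{theo:mix} and \ref{theo:counter}
place the threshold for almost sure homogenization at a power of $\log r$. We do
not determine this power, nor the optimal $\beta$. The operator \eqref{eq:I} is
not given as an inf-sup of homogeneous kernels, and the example does not decide
what happens for such kernels in general ergodic media.

We now compare with earlier work. Fully nonlinear equations of second order
homogenize in every stationary ergodic medium, by Caffarelli, Souganidis and
Wang \cite{CSW05}. Caffarelli and Souganidis \cite{CSo10} obtained a
sub-algebraic rate under mixing conditions, and Armstrong and Smart \cite{AS14}
an algebraic rate under finite range of dependence. All three proofs combine a
subadditive quantity with the ABP estimate.

For nonlocal equations, Schwab treated periodic media in \cite{Sch10}. In
\cite{Sch13} he treated ergodic media, without a rate, for kernels of the form
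$z\cdot A(x)z\,|z|^{-d-\alpha-2}$. These are the kernels for which Guillen and
Schwab \cite{GS12} proved an ABP estimate; see \cite{KKM24} for the associated
processes. For other homogeneous kernels the result of \cite{Sch13} is
conditional on a conjectured ABP-type property of the Caffarelli--Silvestre
class \cite{CS09}. Jiang and Xu \cite{JX26} have recently shown that this class
admits no ABP estimate in any $L^p$ with $p<\infty$. Linear balanced walks with
independent jump rates are studied in \cite{CCKW21}, and rates for symmetric
linear operators are given in \cite{CCKW23}. We know of no earlier rate for
fully nonlinear nonlocal equations in random media, and of no earlier
homogenization theorem in such media for the whole class \eqref{eq:ell}.

Our proof uses neither an ABP estimate nor subadditivity. The solution of the
discounted cell problem at one scale is a weighted average of the solution at
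any smaller scale. We do not know the weights, but every small ball receives
some weight and none receives much. If the solution lies in an interval with
high probability, then it lies in one half of that interval with probability
about $1/2$ at least. By mixing this happens somewhere, and the interval shrinks
at the next scale. The exceptional probability is then restored by excluding two
distant bad regions, a standard device of multiscale analysis; see for instance
\cite{SZ06}. The passage to the limit is a quantitative form of Evans' perturbed
test function method \cite{Eva89}, in the spirit of \cite{CSo10,AS14}. The
counterexample borrows the idea of rare patches with two orientations from
Ziliotto \cite{Zil17}. It exploits the failure of the ABP estimate, which we
derive in the form we need from a Riesz product.

Section \ref{sec:apriori} collects deterministic estimates. Section
\ref{sec:aux} treats the cell problem and is the core of the paper. Theorems
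\ref{theo:rate} and \ref{theo:mix} are proved in Section \ref{sec:limit}, and
Theorem \ref{theo:counter} in Section \ref{sec:counter}.

\section{A priori estimates}\label{sec:apriori}

Write $\br{x}=(1+|x|^2)^{1/2}$. Fix a smooth function $\chi$ with
$0\le\chi\le1$, equal to $1$ on $B_{1/2}$ and to $0$ outside $B_1$. Put
\[
s=\alpha/2,\qquad \Psi(x)=\br{x}^s,\qquad \Theta(x)=(1-\chi(x))|x|^s.
\]
The norms $\|D\Psi(x)\|$ and $\|D\Theta(x)\|$ are bounded. Let $j_\alpha=1$ if
$\alpha<1$ and $j_\alpha=2$ otherwise.

\subsection{Viscosity solutions}

We use viscosity solutions in the sense of \cite{CS09,BI08}, and two known
facts.

First, let $u$ be bounded with $F(Du,x)\ge g$, and let a $C^2$ function
$\varphi$ touch $u$ from above at $x$. Then $Du(x)$, with $\nabla\varphi(x)$ in
place of $\nabla u(x)$, belongs to $\J$, and the inequality holds at $x$ for
this jet. This follows from \eqref{eq:ell} and monotone convergence, as in
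\cite[Lemma 3.3]{CS09}. By \eqref{eq:ell},
\begin{align}\label{eq:point}
\|Du(x)\|\le C\Big(K+|g(x)|+|\xi|+\int(\Delta_zu(x))_+\,d\mu\Big),
\end{align}
where $\xi$ is the first component of the jet. The symmetric statement holds for
supersolutions.

Second, we use the H\"older estimate of Schwab and Silvestre \cite{SS16}; for
even kernels without drift see \cite[Theorem 12.1]{CS09}. There are $\kappa>0$
and $C$, depending on $d,\alpha,\gamma$, such that every bounded continuous $W$
with $\M^+W\ge-1$ and $\M^-W\le1$ in $B_2$, and with $|W|\le\Psi$ in $\R^d$,
satisfies
\begin{align}\label{eq:holder}
|W(x)-W(0)|\le C|x|^\kappa\qquad(|x|\le1).
\end{align}
The estimate is usually stated for $|W|\le1$. This version follows by cutting
$W$ off outside $B_4$.

The next lemma is proved with the methods of \cite{BCI11,MS15}.

\begin{lemma}\label{lem:visc}
\begin{enumerate}
\item[(i)] Let $F_1,F_2$ be operators, and let $u_i$ be bounded continuous
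solutions of $F_i(Du_i,x)=g_i$ in $\R^d$, with $g_i$ bounded and continuous. Let
$\psi$ be continuous, of class $C^2$ near $x_1$, and $O(\br{x}^a)$ for some
$a<\alpha$. Assume that $u_1-u_2-\psi$ has a global maximum at $x_1$, and that
for some $P\in\J$ we have $F_2(\cdot,x)=F_1(P+\cdot,x)$ for $x$ near $x_1$. Then
\[
g_1(x_1)-g_2(x_1)\le\M^+(D\psi(x_1)-P).
\]
\item[(ii)] For $m>0$ and bounded Lipschitz $g$, the equation $mu-F(Du,x)=g$ has
a unique bounded continuous solution. It satisfies
$m|u|\le\sup|F(0,\cdot)+g|$, and $u(x)$ depends continuously on $F\in\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
Constants in this proof may depend on all the data.

\emph{Step 1.} We claim that a bounded continuous solution $u$ of $F(Du,x)=g$,
with $g$ bounded, belongs to $C^\sigma(\R^d)$ for some $\sigma$ with
$(\alpha-1)_+<\sigma<\min(\alpha,1)$. For $\alpha\le1$ this follows from
\eqref{eq:holder}. For $\alpha>1$ fix $\sigma\in(\alpha-1,1)$ and put
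$\omega(x)=|x|^\sigma$. Suppose that $u(x)-u(y)-A\omega(x-y)-\eta\Psi(x)$, with
$0<\eta\le1$, has a positive maximum at $(x,y)$. Then $r=|x-y|>0$ and
$Ar^\sigma\le2\|u\|_\infty$. By maximality,
$\Delta_zu(y)\ge-A\Delta_z\omega(x-y)$ and
\[
\Delta_zu(x)-\Delta_zu(y)\le\eta\Delta_z\Psi(x)-2A\big(\Delta_z\omega(x-y)\big)_-.
\]
By scaling, the integrals of $(\Delta_z\omega(x-y))_\pm$ are positive multiples
of $r^{\sigma-\alpha}$. Hence \eqref{eq:ell}, \eqref{eq:lip} and
\eqref{eq:point} give
\[
-2\|g\|_\infty\le C-cAr^{\sigma-\alpha}+Cr(1+Ar^{\sigma-\alpha}).
\]
This is impossible for large $A$, uniformly in $\eta$. The claim follows as
$\eta\to0$.

\emph{Step 2.} To prove (i), we may add a small multiple of $\Psi(\cdot-x_1)$ to
$\psi$ and so assume that the maximum is strict. Let $(x,y)$ maximize
$u_1(x)-u_2(y)-\psi(x)-|x-y|^2/(2\theta)$. Then $x,y\to x_1$ as $\theta\to0$.
With $\rho=\theta^{1/(2-\sigma)}$, Step 1 gives $|x-y|\le C\rho$. We have
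$\Delta_zu_2(y)\ge-C\rho^\sigma(|z|/\rho)^{j_\alpha}$ for $|z|\le\rho$, and
$\Delta_zu_2(y)\ge-C|z|^\sigma$ for all $z$. So
$\|Du_2(y)\|\le C\rho^{\sigma-\alpha}$ by \eqref{eq:point}. By maximality, the
jet $Du_1(x)-Du_2(y)-D\psi(x)$ has $\xi=0$ and $\vartheta\le0$. Therefore
\begin{align*}
g_1(x)&\le F_1(P+Du_2(y),x)+\M^+(D\psi(x)-P)\\
&\le g_2(y)+C\rho^{1+\sigma-\alpha}+\M^+(D\psi(x)-P).
\end{align*}
Letting $\theta\to0$ proves (i).

\emph{Step 3.} Uniqueness in (ii) follows from (i) with $\psi=\eta\Psi$ and
$\eta\to0$. The bound on $u$ follows by testing with $\pm\eta\Psi$. For
existence, consider
\[
F_\eta(P,x)=F\big((\xi,\vartheta\one_{|z|>\eta}),x\big)
+\int_{|z|\le\eta}\vartheta\,d\mu .
\]
This operator satisfies \eqref{eq:ell}. The error caused by its dependence on
$x$ in Step 2 is at most $C_\eta(|x-y|+|x-y|^2/\theta)$, which tends to zero for
bounded semicontinuous functions too. So comparison holds for $F_\eta$, and
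Perron's method gives a continuous solution. By \eqref{eq:holder} and the
stability of viscosity solutions, a subsequence converges as $\eta\to0$ to a
solution for $F$. The same compactness argument, with uniqueness, gives
continuity in $F$.
\end{proof}

\subsection{Barriers}

From here to the end of Section \ref{sec:aux}, constants depend only on
$d,\alpha,\gamma$ unless we say otherwise. We decrease $\kappa\in(0,\alpha)$ so
that it serves both in \eqref{eq:holder} and in the next lemma.

\begin{lemma}\label{lem:barrier}
Let $W$ be bounded and continuous with $W-\M^+W\le g$ in $\R^d$. Let $T\ge2$ and
$0<r\le1$.
\begin{enumerate}
\item[(a)] If $g\le\Theta(\cdot/T)$, then $W\le\Theta(\cdot/T)+CT^{-\alpha}$.
The same bound holds if we only know that $W-\M^+W\le0$ in $B_T$ and that
$W\le\Theta(\cdot/T)$ outside $B_T$.
\item[(b)] If $g\le\one_{B_r(y)}$, then $W\le Cr^\kappa$.
\item[(c)] If $g\le-\one_{B_r(y)}$ and $|y|\le1$, then $W\le-cr^{d+\alpha}$ in
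$B_1$.
\end{enumerate}
If $g$ is bounded above by a constant plus a non-negative combination of the
three functions in (a)--(c), then $W$ is bounded above in $B_1$ by the same
constant plus the same combination of the three bounds.
\end{lemma}

\begin{proof}
Let $\psi$ be smooth, bounded from below and $O(\Psi)$, with
$\psi-\M^+\psi\ge g$. Testing at a maximum of $W-\psi-\eta\Psi$ and letting
$\eta\to0$ gives $W\le\psi$. We construct such a barrier in each case. The last
assertion then follows because $\M^+$ is sublinear.

(a) Take $\psi=\Theta(\cdot/T)+CT^{-\alpha}$.

(b) Let $a\in(\alpha/2,\alpha)$ and $\Phi=\br{x}^a$. With constants independent
of $a$,
\[
\Delta_z\Phi(x)\ge-C\br{x}^a\min\big(1,|z|/\br{x}\big)^{j_\alpha},\qquad
\Delta_z\Phi(x)\ge c|z|^a\ \text{ for }|z|\ge C\br{x}.
\]
Hence $\M^-\Phi(x)\ge\br{x}^{a-\alpha}\big(c(\alpha-a)^{-1}-C\big)$. Fix $a$ so
close to $\alpha$ that the last factor is positive, and let
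$C_2=\sup|\M^+\Phi|$. Take
\[
\psi(x)=C_1r^{\alpha-a}\Big(\Phi(x-y)-r^a\Phi\big(\tfrac{x-y}r\big)+C_2\Big).
\]
The difference of the first two terms in the bracket lies in $[0,1]$. For large
$C_1$ we obtain $\psi-\M^+\psi\ge\one_{B_r(y)}$ and $\psi\le Cr^{\alpha-a}$.

(c) Let $\varphi=\chi((\cdot-y)/r)+c_1r^d\chi(\cdot/2)$. In
$B_2\setminus B_r(y)$ the first summand vanishes and its image under $\M^-$ is
at least $cr^d$. So $\varphi-\M^-\varphi\le0$ there if $c_1$ is small. The same
inequality holds outside $B_2$, where $\varphi$ attains its minimum $0$. In
$B_r(y)$ we have $\varphi-\M^-\varphi\le Cr^{-\alpha}$. Take
$\psi=-cr^\alpha\varphi$.
\end{proof}

\subsection{The cell problem at two scales}

For $P\in\J$ and $R\ge1$ let $V_R=V_R^P$ be the bounded solution of
\begin{align}\label{eq:cell}
V_R=F\big(P+R^\alpha DV_R,x\big)\qquad\text{in }\R^d.
\end{align}
Lemma \ref{lem:visc}, applied to $R^\alpha V_R$, gives
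\begin{align}\label{eq:Vbounds}
|V_R^P|\le K_P:=K+\gamma\|P\|,\qquad \M^-(P-Q)\le V_R^P-V_R^Q\le\M^+(P-Q).
\end{align}

\begin{lemma}\label{lem:two}
Let $R'>R$ and $\sigma=(R/R')^\alpha$. Then $V_{R'}=\sigma V_R+(1-\sigma)W$,
where
\[
W-R'^\alpha\M^+W\le V_R\le W-R'^\alpha\M^-W .
\]
\end{lemma}

\begin{proof}
Define $W$ by $(R'^\alpha-R^\alpha)W=R'^\alpha V_{R'}-R^\alpha V_R$. By Lemma
\ref{lem:visc}(i),
\[
(R'^\alpha-R^\alpha)\M^+W\ge V_{R'}-V_R=(1-\sigma)(W-V_R).
\]
The other inequality is symmetric.
\end{proof}

After dilation by $R'$, Lemma \ref{lem:barrier} applies to $W$ with $g=V_R$, and
to $-W$ with $g=-V_R$.

\section{The cell problem in a random medium}\label{sec:aux}

\begin{proposition}\label{prop:cell}
There are $L\ge2$, $\beta_0>0$ and $p_*$, depending only on $d,\alpha,\gamma$,
such that under the hypotheses of Theorem \ref{theo:rate} or of Theorem
\ref{theo:mix} the following holds. Let $R_k=L^k$. There is a deterministic
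operator $\bar F$, independent of $x$, such that
\[
\E_k(P)=\sup_{x\in\R^d}\frac{|V^P_{R_k}(x)-\bar F(P)|}{\Psi(x/R_k)}
\]
satisfies, for all $P\in\J$ and $k,t\ge1$,
\begin{align}
\PP\big(\E_k(P)>CtK_PR_k^{-\beta_0}\big)&\le Ce^{-\sqrt t}
&&\text{in setting (I)},\label{eq:cellI}\\
\PP\big(\E_k(P)>CK_P/k\big)&\le Ck^{-2}
&&\text{in setting (II)}.\label{eq:cellII}
\end{align}
In \eqref{eq:cellII} the constant also depends on $\varrho$.
\end{proposition}

The proof takes up this section. Fix $P$ and set
\[
\Q(R,m,\delta;t)=\sup_{y\in\R^d}\PP\Big(\sup_{B_R(y)}|V_R-m|>t\delta\Big).
\]
A \emph{tail function} is a function $q(t)=ht^{-p}e^{-b\sqrt t}$ with $h>0$,
$b\ge0$ and $p\ge4d/\alpha$. In the next three lemmas we assume that
\begin{align}\label{eq:hyp}
\Q(R,m,\delta;t)\le q(t)\qquad(t\ge1)
\end{align}
for some $R\ge1$, $m\in\R$, $\delta>0$ and some tail function $q$. The constants
in these lemmas do not depend on $h$, $b$ or $p$. We write
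$U_{R'}=(V_{R'}-m)/\delta$. Lemma \ref{lem:two} holds for $U$ in place of $V$.

For $T\ge2$ and $t\ge1$ consider the event
\[
E(y,T,t)=\Big\{|U_R|\le t\Big(1+\Theta\big(\tfrac{\cdot-y}{TR}\big)\Big)
\text{ in }\R^d\Big\}.
\]
The ball $B_{2^{i+1}TR}(y)$ is covered by $C(2^iT)^d$ balls of radius $R$, and
$q(2^{is}t)\le2^{-2di}q(t)$. Summing over dyadic annuli gives
\begin{align}\label{eq:E}
\PP\big(E(y,T,t)^c\big)\le CT^dq(t).
\end{align}
On $E(y,T,t)$, Lemmas \ref{lem:two} and \ref{lem:barrier}(a) give
\begin{align}\label{eq:prop}
|U_{R'}|\le t\Big(1+C\big(\tfrac{R'}{TR}\big)^\alpha
+\Theta\big(\tfrac{\cdot-y}{TR}\big)\Big)\qquad(R\le R'\le TR/2).
\end{align}
The same bound holds for the function $W$ of Lemma \ref{lem:two} associated with
$U_R$ and $U_{R'}$.

\subsection{Localization}

The error in the next lemma is small relative to $\delta$, and not merely in
absolute terms. This is what allows us to iterate with a fixed ratio of scales.

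\begin{lemma}\label{lem:loc}
Let $R'\ge R$ and $J\ge2$. Let $Y$ be either $U_{R'}(y)$ or
$\sup_{B_{R'}(y)}|U_{R'}|$. There is an $\F(B_{JR'}(y))$-measurable variable
$\hat Y$ such that
\[
\PP\big(|Y-\hat Y|>CtJ^{-\alpha}\big)\le C(JR'/R)^dq(t)\qquad(t\ge1).
\]
\end{lemma}

\begin{proof}
Put $B=B_{JR'}(y)$. Let $F'$ be a conditionally independent copy of $F$ given
$\F(B)$. It has law $\PP$ and agrees with $F$ on $\J\times B$. Denote the
corresponding quantities by $U'$ and $Y'$.

Suppose that $E(y,JR'/R,t)$ holds for both $F$ and $F'$, and let
$Z=U_{R'}-U'_{R'}$. By \eqref{eq:prop}, $|Z|\le Ct\,\Theta((\cdot-y)/(JR'))$
outside $B$. By Lemma \ref{lem:visc}(i), $Z-R'^\alpha\M^+Z\le0$ in $B$, and the
same holds for $-Z$. Lemma \ref{lem:barrier}(a) gives $|Z|\le CtJ^{-\alpha}$ in
$B_{R'}(y)$, hence $|Y-Y'|\le CtJ^{-\alpha}$.

Let $\hat Y$ be a conditional median of $Y$ given $\F(B)$. The weak
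symmetrization inequality gives $\PP(|Y-\hat Y|>a)\le2\PP(|Y-Y'|>a)$ for $a>0$.
Now use \eqref{eq:E}.
\end{proof}

\subsection{Shrinking the interval}

\begin{lemma}\label{lem:shrink}
There are $N$ and $\ell_0$ such that the following holds for every integer
$\ell\ge\ell_0$ with $q(1)\le\ell^{-N}$. There is a deterministic $m'$ with
$|m'-m|\le\delta$ and
\[
\Q\big(\ell^4R,m',(1-\ell^{-N})\delta;t\big)\le
\begin{cases}
\ell^N\big(q(1)+\varrho(R)\big)+(3/4)^\ell&\text{if }1\le t\le2,\\
\ell^Nq(t/2)&\text{if }t\ge2.
\end{cases}
\]
\end{lemma}

\begin{proof}
Put $R_1=\ell R$, $R_2=\ell^4R$ and $T=\ell^{N_1}$, where $N_1\ge5$ is chosen
below. Let $\eta=C(\ell^4/T)^\alpha$ be the error term in \eqref{eq:prop} for
$R'=R_2$. By stationarity the law of $Y_x=U_{R_1}(x)$ is the same for all
$x\in\Z^d$. We assume $\PP(Y_0\le0)\ge\frac12$. Otherwise
$\PP(Y_0\ge0)\ge\frac12$, and the argument is symmetric.

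\emph{Step 1: a low point.} Fix $y$. Choose lattice points
$x_1,\dots,x_\ell\in B_{R_2}(y)$ at mutual distances at least $3\ell^2R$. Lemma
\ref{lem:loc} with $J=\ell$ gives $\F(B_{\ell^2R}(x_i))$-measurable variables
$\hat Y_i$ with
\[
\PP\big(|Y_{x_i}-\hat Y_i|>\tfrac18\big)\le C\ell^{2d}q(1)\le\tfrac14 .
\]
In particular $\PP(\hat Y_i>\frac18)\le\frac34$. Applying \eqref{eq:mix}
$\ell-1$ times, we find that outside an event of probability at most
$(3/4)^\ell+C\ell^{2d+1}(q(1)+\varrho(R))$ there is an index $i$ with
$Y_{x_i}\le\frac14$.

\emph{Step 2: a low ball.} Assume also that $E(y,T,1)$ holds. Write
$U_{R_1}=\ell^{-\alpha}U_R+(1-\ell^{-\alpha})W$ as in Lemma \ref{lem:two}. By
\eqref{eq:prop}, both $|U_R|$ and $|W|$ are at most $C\Psi((\cdot-x_i)/R_1)$.
The H\"older estimate \eqref{eq:holder} at scale $R_1$ shows that $W$ oscillates
by at most $C\ell^{-\kappa}$ in $B_R(x_i)$. Hence $U_{R_1}\le\frac12$ in
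$B_R(x_i)$, and
\[
U_{R_1}\le1+\eta+\Theta\big(\tfrac{\cdot-y}{TR}\big)-\tfrac12\one_{B_R(x_i)}
\qquad\text{in }\R^d .
\]

\emph{Step 3: the next scale.} Apply Lemma \ref{lem:two} to the scales $R_1$ and
$R_2$, and then Lemma \ref{lem:barrier}(a),(c). Together with \eqref{eq:prop}
this gives
\[
-1-\eta\le U_{R_2}\le1+2\eta-\theta\quad\text{in }B_{R_2}(y),\qquad
\theta=c\ell^{-4(d+\alpha)}.
\]
Fix $N_1$ so large that $\eta\le\theta/8$ for large $\ell$. Then
$|U_{R_2}+\theta/2|\le1-\theta/4$ in $B_{R_2}(y)$. Put $m'=m-\theta\delta/2$,
which does not depend on $y$. The first bound follows from Step 1 and
\eqref{eq:E} if $N$ is large.

For $t\ge2$, on $E(y,T,t/2)$ we have
$|U_{R_2}+\theta/2|\le\frac t2(1+\eta)+\frac\theta2\le(1-\ell^{-N})t$ in
$B_{R_2}(y)$. So the second bound follows from \eqref{eq:E}.
\end{proof}

\subsection{Improving the probability}

\begin{lemma}\label{lem:amplify}
Let $\nu=\kappa/8$. There are $N$ and $n_0$ such that for $n\ge n_0$ and $t\ge1$
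\[
\Q\big(nR,m,(1+n^{-\nu})\delta;t\big)\le
n^N\big(q(t)^2+q(n^\nu t)+\varrho(R)\big).
\]
\end{lemma}

\begin{proof}
Put $J=n^{1/2}$, $T=n^2$, $\tau=n^\nu t$ and $\eta=n^{-\nu}/4$. Fix $y$, and
cover $B_{TR}(y)$ by $CT^d$ balls $B_R(x)$ with centres in it. Call a centre $x$
\emph{bad} if $Y_x=\sup_{B_R(x)}|U_R|>(1+2\eta)t$.

For large $n$ we have $C\tau J^{-\alpha}\le\eta t$. So Lemma \ref{lem:loc} gives
an $\F(B_{JR}(x))$-measurable $\hat Y_x$ with
$\PP(|Y_x-\hat Y_x|>\eta t)\le CJ^dq(\tau)$. In particular
\[
\PP\big(\hat Y_x>(1+\eta)t\big)\le q(t)+CJ^dq(\tau).
\]
If $|x-x'|\ge3JR$, then \eqref{eq:mix} yields
\[
\PP(x\text{ and }x'\text{ are bad})\le
C\big(q(t)^2+J^dq(\tau)+T^d\varrho(R)\big).
\]
We sum over pairs and use \eqref{eq:E}. Outside an event whose probability is at
most the right side of the assertion, $E(y,T,\tau)$ holds and any two bad
centres are closer than $3JR$. In that case there is a point $x_0$ with
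\[
|U_R|\le(1+2\eta)t+2\tau\one_{B_{4JR}(x_0)}
+2\tau\,\Theta\big(\tfrac{\cdot-y}{TR}\big)\qquad\text{in }\R^d.
\]
Lemmas \ref{lem:two} and \ref{lem:barrier}(a),(b) now give, in $B_{nR}(y)$,
\[
|U_{nR}|\le(1+2\eta)t+C\tau\big((J/n)^\kappa+n^{-\alpha}\big)
\le(1+2\eta+Cn^{-3\nu})t\le(1+n^{-\nu})t.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{prop:cell}}

We may take the same $N\ge1$ in Lemmas \ref{lem:shrink} and \ref{lem:amplify}.
Let $n=\ell^{N'}$ with a fixed integer $N'>N/\nu$. For large $\ell$,
\[
(1-\ell^{-N})(1+n^{-\nu})\le1-\theta,\qquad\theta:=\ell^{-N}/2 .
\]
Put $L=\ell^4n$ and fix $p\ge\max(4d/\alpha,(2N+1)/\nu)$. Let
\[
q(t)=ht^{-p}e^{-b\sqrt t},\qquad h=(3/4)^\ell,
\]
with $b=1$ in setting (I) and $b=0$ in setting (II).

Assume \eqref{eq:hyp} and $\varrho(R)\le h$. The bound of Lemma \ref{lem:shrink}
is at most the tail function
\[
q_1(t)=9\cdot2^p\ell^Nh\,t^{-p}e^{-b\sqrt{t/2}} .
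\]
We apply Lemma \ref{lem:amplify} at scale $\ell^4R$ with this tail function.
Since $n^\nu\ge2$,
\[
n^N\big(q_1(t)^2+q_1(n^\nu t)\big)\le
n^N\big(81\cdot4^p\ell^{2N}h+9\cdot2^p\ell^Nn^{-\nu p}\big)\,q(t).
\]
The factor in front of $q(t)$ tends to zero as $\ell\to\infty$. Fix $\ell$ so
large that it is at most $\frac12$. We have shown that \eqref{eq:hyp} and
$\varrho(R)\le h$ imply
\begin{align}\label{eq:step}
\Q\big(LR,m',(1-\theta)\delta;t\big)\le\tfrac12q(t)+n^N\varrho(R)\qquad(t\ge1)
\end{align}
for some $m'$ with $|m'-m|\le\delta$. If $|m|\le K_P$, then by
\eqref{eq:Vbounds} we may project $m'$ onto $[-K_P,K_P]$. Note also that
\eqref{eq:hyp} holds trivially for $m=0$, $\delta=K_P$ and any $R$.

In setting (I), induction gives numbers $m_k$ such that \eqref{eq:hyp} holds for
$(R_k,m_k,\delta_k)$, where $\delta_k=(1-\theta)^kK_P$ and
$|m_{k+1}-m_k|\le\delta_k$. The limit $\bar F(P)$ of $m_k$ exists and
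$|m_k-\bar F(P)|\le\delta_k/\theta$. Define $\beta_0$ by
$L^{-\beta_0}=1-\theta$. Then \eqref{eq:cellI} follows from \eqref{eq:E} with
$T=2$.

In setting (II) put $p_*=2p$, so that $\varrho(R_k)\le Ck^{-2p}$ for large $k$.
We start the induction at a large index $k_0$ and take $\delta_k=K_P(k_0/k)^2$.
Then $\delta_{k+1}\ge(1-\theta)\delta_k$ and $\varrho(R_k)\le h$ for $k\ge k_0$.
At step $k+1$ only $t\le2K_P/\delta_{k+1}$ matters, because the probability
vanishes for larger $t$. For these $t$ we have $q(t)\ge ck_0^{2p}k^{-2p}$. So
$n^N\varrho(R_k)\le\frac12q(t)$ if $k_0$ is large, and \eqref{eq:step} closes
the induction. Again $m_k$ has a limit $\bar F(P)$, now with
$|m_k-\bar F(P)|\le CK_P/k$. Estimate \eqref{eq:E} with $T=2$ and $t=k$ gives
\eqref{eq:cellII}.

In both cases $\bar F(P)$ is the limit in probability of $V^P_{R_k}(0)$. By
\eqref{eq:Vbounds} it satisfies \eqref{eq:ell} and $|\bar F(0)|\le K$. \qed

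If $F(S_\eps P+Q,x)=F(P+Q,x)$ for all $P,Q,x$, then $V^{S_\eps P}_R=V^P_R$. If
$F$ is linear, then $V_R^P$ is linear in $P$. This justifies the remark after
Theorem \ref{theo:rate}.

\section{Passage to the limit}\label{sec:limit}

In this section the constants $C,c$ may also depend on $K$, but exponents do
not. For $A\ge1$ let $\K_A$ be the set of jets such that $|\xi|\le A$, the
function $\vartheta$ is $A$-Lipschitz, and
$|\vartheta(z)|\le A\min(1,|z|^{j_\alpha})$. Put
\[
e_k(A)=\sup_{P\in\K_A}\E_k\big(S_{1/R_k}P\big).
\]
The following estimate is deterministic.

\begin{proposition}\label{prop:test}
Let $N_0=5+8/(2-\alpha)$. There is $\iota_0>0$ with the following property. If
$0<\iota\le\iota_0$, $R_k\le1/\eps<R_{k+1}$ and
$e_k(\iota^{-N_0})\le\iota^{N_0}$, then
$|u^\eps-\bar u^\eps|\le C\iota\Psi$ in $\R^d$ for all $g$ with
$\|g\|_\infty,\|\nabla g\|_\infty\le K$.
\end{proposition}

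\begin{proof}
Write $u=u^\eps$, $\bar u=\bar u^\eps$, $G(P,x)=F(S_\eps P,x/\eps)$ and
$\bar G=\bar F\circ S_\eps$. We have $|u|,|\bar u|\le2K$. Comparison with
translates shows that $\bar u$ is $K$-Lipschitz. By symmetry it suffices to
bound $u-\bar u$ from above.

Let $(x_0,y_0)$ maximize
\[
u(x)-\bar u(y)-\frac{|x-y|^2}{2\iota}-\iota\Psi(x).
\]
We may assume that the maximum is positive, and we have to show that
$u(x_0)-\bar u(y_0)\le C\iota$. Note that $\Psi(x_0)\le C/\iota$, and that
$\zeta=(x_0-y_0)/\iota$ satisfies $|\zeta|\le2K$.

\emph{Step 1: the test function.} Put $r=\iota^{2/(2-\alpha)}\le\iota$,
$\rho=\iota r^2$ and
\[
\varphi(z)=\chi\big(\tfrac zr\big)\Big(\zeta\cdot z+\frac{|z|^2}{2\iota}\Big)
+\Big(1-\chi\big(\tfrac zr\big)\Big)\big(\bar u(y_0+z)-\bar u(y_0)\big).
\]
This function is bounded by $C$, is $C$-Lipschitz, and is quadratic in
$B_{r/2}$. We compare $(x_0,y_0)$ with $(x_0+z,y_0)$, with $(x_0+z,y_0+z)$ and
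with $(x_0,y_0+z)$. This gives
\begin{gather}
u(x_0+z)-u(x_0)\le\varphi(z)+\iota\big(\Psi(x_0+z)-\Psi(x_0)\big),
\label{eq:touch}\\
\bar u(y_0+z)-\bar u(y_0)\ge\zeta\cdot z-\frac{|z|^2}{2\iota}.\notag
\end{gather}
So $\bar u$ is touched from below at $y_0$, and
$\varphi(z)\le\bar u(y_0+z)-\bar u(y_0)+\iota^{-1}|z|^2\one_{B_r}(z)$. For
$P=D\varphi(0)$ we deduce
\begin{align}\label{eq:Gbar}
\bar G(P)\le\bar G(D\bar u(y_0))+C\iota^{-1}r^{2-\alpha}
\le\bar u(y_0)-g(y_0)+C\iota .
\end{align}
Moreover $P\in\K_{C/r}$. Splitting the integral at $|z|=r/4$ gives
\begin{align}\label{eq:jetcont}
\|D\varphi(z_1)-P\|\le C\rho r^{-2}=C\iota\qquad(|z_1|\le\rho).
\end{align}

\emph{Step 2: the corrector.} Let $R=R_k$, $V=V_R^{S_\eps P}$ and
\[
w(x)=(\eps R)^\alpha\big(V(x/\eps)-\bar G(P)\big).
\]
By \eqref{eq:cell}, $G(P+Dw,x)=V(x/\eps)$. Since $1/L<\eps R\le1$, we have
$S_\eps P=S_{1/R}P'$ with $P'\in\K_{C/r}\subset\K_{\iota^{-N_0}}$. Hence
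\begin{align}\label{eq:w}
|w(x)|\le|V(x/\eps)-\bar G(P)|\le C\iota^{N_0}\Psi(x).
\end{align}

\emph{Step 3: comparison.} Put
$\psi(x)=\varphi(x-x_0)+\iota\Psi(x)+\iota\Psi(x-x_0)$ and $\Xi=u-w-\psi$. We
use \eqref{eq:touch}, \eqref{eq:w} and $\Psi(x)\le\Psi(x_0)+\Psi(x-x_0)$ to
obtain
\[
\Xi(x)-\Xi(x_0)\le C\iota^{N_0-1}-\frac\iota2\big(\Psi(x-x_0)-1\big).
\]
Since $\iota^{N_0}=\iota^3\rho^2$, the right side is negative for
$|x-x_0|\ge\rho$ if $\iota_0$ is small. So $\Xi$ attains its maximum at a point
$x_1\in B_\rho(x_0)$. Lemma \ref{lem:visc}(i) and \eqref{eq:jetcont} give
\[
u(x_1)-g(x_1)-V(x_1/\eps)\le\M^+(D\psi(x_1)-P)\le C\iota .
\]
With \eqref{eq:Gbar} and \eqref{eq:w} this yields
$u(x_1)\le\bar u(y_0)+C\iota$. Finally, $\Xi(x_1)\ge\Xi(x_0)$ implies
$u(x_0)\le u(x_1)+C\iota$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:rate}]
For $0<\eta\le\frac12$, the set $\K_A$ has an $\eta$-net in $\J$ with at most
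$\exp(C(A/\eta)^{N_2})$ elements, where $N_2=N_2(d,\alpha)$. Indeed, outside an
annulus whose radii are powers of $A/\eta$, the contribution to the norm is at
most $\eta/4$. On this annulus we approximate $\vartheta$ by step functions
whose mesh and value spacing are powers of $\eta/A$.

By \eqref{eq:Vbounds}, $\E_k$ is $2\gamma$-Lipschitz on $\J$. Also $K_P\le CA$
on $\K_A$. Let $\iota_k=R_k^{-\beta_1}$. We apply \eqref{eq:cellI} with
$t=R_k^{\beta_0/2}$ to the images under $S_{1/R_k}$ of a net with
$A=\iota_k^{-N_0}$ and $\eta=\iota_k^{N_0}/(4\gamma)$. If $\beta_1>0$ is small,
depending only on $d,\alpha,\gamma$, we obtain
\[
\PP\big(e_k(\iota_k^{-N_0})>\iota_k^{N_0}\big)
\le C\exp\big(-\tfrac12R_k^{\beta_0/4}\big).
\]
Let $k^*$ be the first index such that $\iota_k\le\iota_0$ and
$e_k(\iota_k^{-N_0})\le\iota_k^{N_0}$ for all $k\ge k^*$. Put
$\eps_0=1/R_{k^*}$. The theorem follows from Proposition \ref{prop:test}, with
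$\beta=\min(\beta_1,\beta_0/5)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:mix}]
By \eqref{eq:cellII} and the Borel--Cantelli lemma, almost surely
$\E_k(S_{1/R_k}P)\to0$ for all $P$ in a countable dense subset of $\J$. These
functions of $P$ are uniformly Lipschitz, and $\K_A$ is compact. Hence almost
surely $e_k(A)\to0$ for every $A$. Now apply Proposition \ref{prop:test} with
fixed $\iota$, enlarging $K$ if necessary, and let $\iota\to0$.
\end{proof}

\section{Media without homogenization}\label{sec:counter}

Constants in this section depend on $d,\alpha,\lambda$.

\subsection{A periodic subsolution}

For a function $v$ of the single variable $t=x_1$, polar coordinates give
\begin{align}\label{eq:1d}
Iv(t)=c_1\int_\R\big(\Delta^e_hv(t)+\lambda_1|\Delta^e_hv(t)|\big)
\frac{dh}{|h|^{1+\alpha}},
\end{align}
where $c_1>0$ and $0<\lambda_1<1$. To see that $\lambda_1>0$, exchange $z_1$ and
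$z_2$ in the integral of $(z_1^2-z_2^2)|z_1|^\alpha$ over the unit sphere. For
functions of $x_2$ the sign of $\lambda_1$ is reversed.

The next lemma says that $Iv$ can be bounded below everywhere and large on most
of the period. The linear operator in its proof is modelled on Ching's example
in the theory of pseudo-differential operators \cite{Chi72}.

\begin{lemma}\label{lem:riesz}
For every integer $N\ge1$ there are smooth $2\pi$-periodic functions $v$ and
$Y>0$ of $x_1$ such that
\[
|v|\le1,\qquad Iv\ge Y-2,\qquad
\frac1{2\pi}\int_0^{2\pi}\frac{dt}{Y(t)}\le e^{-cN},\qquad
|(\log Y)'|\le e^{CN^2}.
\]
\end{lemma}

\begin{proof}
The function $G(t)=-\cos t+\lambda_1\cos^2t$ has positive mean and $|G|\le2$.
Fix $\tau\in(0,\frac14)$ so small that $1-\tau G+2\tau^2G^2$ has mean less than
$1$. For an integer $m\ge5$ put $Y_0=1$ and
\[
Y_j(t)=\prod_{i=1}^j\big(1+\tau G(m^it)\big),\qquad
v(t)=\frac\tau A\sum_{j=1}^Nm^{-j\alpha}\,Y_{j-1}(t)\cos(m^jt),
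\]
where $A=c_1\int(1-\cos h)|h|^{-1-\alpha}dh$. Let $Y=Y_N$. We have
$(1+\tau G)^{-1}\le1-\tau G+2\tau^2G^2$, a trigonometric polynomial of degree
$4$. Since $m\ge5$, the mean of the product of its dilates by $m,\dots,m^N$ is
the product of the means. This gives the bound on $1/Y$.

Define $b(t,h)=-\cos(m^jt)$ if $m^{-1/2}\le m^j|h|<m^{1/2}$ for some
$1\le j\le N$, and $b=0$ otherwise. As $|b|\le1$, \eqref{eq:1d} gives
\[
Iv(t)\ge c_1\int_\R\Delta_h^ev(t)\,\big(1+\lambda_1b(t,h)\big)
\frac{dh}{|h|^{1+\alpha}} .
\]
The right side is linear in $v$, so we treat the summands separately. The
function $Y_{j-1}$ is bounded by $2^N$ and has degree at most $4m^{j-1}$. With
$h'=m^jh$, Bernstein's inequality gives
\begin{align*}
\Delta^e_h\big[Y_{j-1}\cos(m^j\cdot)\big](t)
={}&-Y_{j-1}(t)\cos(m^jt)(1-\cos h')\\
&+O\Big(2^N\min\Big(\frac{h'^2}m,\frac{|h'|}m,1\Big)\Big).
\end{align*}
The error term, and the range $|h'|\notin[m^{-1/2},m^{1/2})$, contribute
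$O(2^Nm^{-c})$ to the integral for the $j$th summand. Up to such an error, this
integral equals $\tau Y_{j-1}(t)G(m^jt)=Y_j(t)-Y_{j-1}(t)$. Summation yields
$Iv\ge Y-1-CN2^Nm^{-c}$. Take $m=2^{C'N}$ with a large integer $C'$. Then
$Iv\ge Y-2$, $|v|\le1$ and $|(\log Y)'|\le Cm^N$.
\end{proof}

\subsection{Proof of Theorem \ref{theo:counter}}

\emph{Step 1: the medium.} For $n\ge2$ take $v_n$ and $Y_n$ from Lemma
\ref{lem:riesz}, with $N$ of order $\log n$ and so large that the mean of
$1/Y_n$ is at most $n^{-3}$. Let $b_n=\exp(C\log^2n)\ge1$ bound $|(\log Y_n)'|$,
and put
\[
\omega_n=\min\big(1,(\log(8e/Y_n))_+\big).
\]
This function is $b_n$-Lipschitz. The $b_n^{-1}$-neighbourhood of its support
lies in $\{Y_n\le8e^2\}$, so it has density at most $Cn^{-3}$. Distinguishing
the cases $Y_n\le8$ and $Y_n>8$, we find
\begin{align}\label{eq:sub}
I(v_n/4)-1+2\omega_n\ge\tfrac12 .
\end{align}

Define scales by $r_2=1$, $l_n=b_nr_n$, $d_n=nl_n$ and $r_{n+1}=2d_n$. Then
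$r_{n+1}\ge4r_n$ and $\log d_n\le Cn\log^2n$. The patch of level $n$ is
\[
\pi_n(x)=\omega_n(x_i/l_n)\,\chi\big(x/(2d_n)\big),
\]
where $i=1$ for even $n$ and $i=2$ for odd $n$. It is $C/r_n$-Lipschitz, and the
$r_n$-neighbourhood of its support has volume at most $Cn^{-3}d_n^d$.

Let $\Pi_n$ be independent Poisson processes on $\R^d$ with intensities
$a_nd_n^{-d}$. We take $a_n=n$ for (a) and $a_n=1/n$ for (b). With the
convention $\max\emptyset=0$, set
\[
\zeta_n(x)=\max_{y\in\Pi_n}\pi_n(x-y),\qquad f_1=0,\qquad
f_n=(1-\zeta_n)f_{n-1}+(-1)^n\zeta_n .
\]
Then $|f_n|\le1$, and $f_n$ has Lipschitz constant at most $C\sum_kr_k^{-1}$.
The probability that $\zeta_n$ does not vanish on $B_{r_n}$ is at most
$Ca_nn^{-3}\le Cn^{-2}$. So almost surely $f=\lim f_n$ exists, and $f=f_n$ on
$B_{d_n}$ for all large $n$. The field $f$ is stationary and ergodic, being a
factor of a Poisson process on $\R^d\times\mathbb N$.

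\emph{Step 2: oscillation of $u^\eps$.} Call $n$ \emph{active} if $\Pi_n$ has a
point $y$ in $B_{d_n/2}$. By the Borel--Cantelli lemmas, in case (a) almost
surely all large $n$ are active. In case (b) almost surely infinitely many even
and infinitely many odd $n$ are active.

Let $n$ be large, even and active. Then $f(x)\ge-1+2\omega_n((x_1-y_1)/l_n)$ in
$B_{d_n/2}$. Put $\eps_n=(\sqrt n\,l_n)^{-1}$ and
\[
w(x)=\tfrac14n^{-\alpha/2}\,v_n\big((x_1/\eps_n-y_1)/l_n\big).
\]
By \eqref{eq:sub} and scaling, $Iw+f(\cdot/\eps_n)\ge\frac12$ in
$B_{\sqrt n/2}$. The function $W=w+\frac12-n^{-\alpha/2}-u^{\eps_n}$ is at most
$2$ in $\R^d$, and in this ball it satisfies
\[
\M^+W\ge Iw-Iu^{\eps_n}\ge\tfrac12-u^{\eps_n}\ge W .
\]
Lemma \ref{lem:barrier}(a) gives $u^{\eps_n}\ge\frac12-Cn^{-\alpha/2}$ in
$B_{\sqrt n/4}$. For odd active $n$ we use $-v_n$ as a function of $x_2$, and
obtain $u^{\eps_n}\le-\frac12+Cn^{-\alpha/2}$ in the same way. This proves the
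main assertion and (a).

\emph{Step 3: the mixing rate.} Let $a_n=1/n$, and let $U_1,U_2,A,r$ be as in
\eqref{eq:mix}. The restriction of $f$ to $U_i$ depends only on the points of
$\Pi_n$ in $U_i-\operatorname{supp}\pi_n$, for $n\ge2$. The two restrictions
become independent if we delete the points that belong to both families. So the
left side of \eqref{eq:mix} is at most four times the expected number of such
points.

Let $n_0$ be the first level with $4d_{n_0}\ge r$. Lower levels contribute
nothing. Level $n_0$ contributes at most $CA^d/n_0$. For $n>n_0$ we have
$r_n\ge r/2$, so $U_1$ is covered by $CA^d$ balls of radius $r_n$, and level $n$
contributes at most $CA^dn^{-4}$. Hence \eqref{eq:mix} holds with
$\varrho(r)=C/n_0$. Since $\log r\le Cn_0\log^2n_0$, this proves (b). \qed

\end{document}
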